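\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\II}{\mathrm{II}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inrad}{inrad}
\DeclareMathOperator{\tr}{tr}

\title[Fibers of collapsed manifolds]{Fibers of collapsed manifolds are almost nonnegatively curved}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
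We consider manifolds, with or without boundary, that collapse under a lower sectional curvature bound. For closed manifolds converging to a Riemannian manifold, we show that the fibers acquire a uniform lower curvature bound after a $C^0$-small change of their metrics. We prove that almost nonnegative curvature in the generalized sense is the same as almost nonnegative curvature, which answers a question of Kapovitch, Petrunin and Tuschmann. It follows that every almost nonnegatively curved manifold has a finite cover which fibers over a nilmanifold with a simply connected, almost nonnegatively curved fiber. We also show that the spaces of directions of a collapsed limit of $n$-manifolds are limits of almost nonnegatively curved $(n-1)$-manifolds. For inradius collapse to an almost regular space, we obtain almost nonnegatively curved fibers with totally geodesic boundary.
\end{abstract}

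\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

The subject of this paper is the geometry of the directions that disappear when Riemannian manifolds collapse under a lower sectional curvature bound. Under a two-sided bound this geometry is well understood: the collapse takes place along almost flat fibers (\cite{Fu}, \cite{CFG}). Under a lower bound alone, Yamaguchi \cite{Ya} proved that a manifold close to a fixed closed Riemannian manifold still fibers over it. One expects the fibers to be almost nonnegatively curved. Here a closed manifold is \emph{almost nonnegatively curved} if for every $\ve>0$ it has a metric with
\[
   K\cdot\diam^2\ge-\ve .
\]

Many topological consequences of this expectation were verified in \cite{Ya}, \cite{FY} and \cite{KPT}. Since the second fundamental forms of the fibers are not controlled, those arguments take place in the ambient manifold. Accordingly, the fibers were only known to be almost nonnegatively curved \emph{in a generalized sense} (Definition \ref{def:gen}), in which the curvature bound is imposed on a metric on the product of the fiber with $\R^k$. Kapovitch, Petrunin and Tuschmann \cite[Section 1]{KPT} left open whether the two notions agree. The fibration theorem has since been extended to Alexandrov spaces by Fujioka \cite{Fj} and Jiang and Yao \cite{JY}, without a curvature bound for the fibers.

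The same issue arises for manifolds with boundary. Building on Wong's extension procedure \cite{Wo}, Yamaguchi and Zhang \cite{YZ} studied \emph{inradius collapse}, that is, convergence in which
\[
   \inrad(M_i)=\sup_{x\in M_i}d(x,\pa M_i)\to0 .
\]
Over an almost regular limit they found two types of fiber bundles \cite[Theorem 1.4]{YZ}, with fibers that are again almost nonnegatively curved in a generalized sense.

We are thus led to the following.

\begin{prob}\label{prob}
\leavevmode
\begin{enumerate}
\item Do the fibers of a collapse under a lower curvature bound themselves collapse to a point under a lower curvature bound?
\item Is a manifold that is almost nonnegatively curved in the generalized sense almost nonnegatively curved?
\end{enumerate}
\end{prob}

We answer both questions affirmatively. Our first result is a fibration theorem with curvature control on the fibers.

\begin{thm}\label{thm:fib}
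Let $N$ be a closed Riemannian manifold. There are positive constants $\ve_0$ and $C$, depending only on $N$, with the following property. Let $(M,g)$ be a closed Riemannian manifold with
\[
   K_M\ge-1,\qquad d_{GH}(M,N)<\ve\le\ve_0 .
\]
Then there is a smooth fiber bundle $f:M\to N$ with connected fibers, which is a $C\ve$-approximation and a $C\sqrt\ve$-almost Riemannian submersion. The fibers $F_z=f^{-1}(z)$ carry Riemannian metrics $g_z$, depending smoothly on $z\in N$, such that
\begin{enumerate}
\item $g\le g_z\le(1+C\ve)g$ on $TF_z$;
\item $K_{g_z}\ge-C$;
\item $\diam(F_z,g_z)\le C\ve$.
\end{enumerate}
\end{thm}

The bound in (2) holds at the original scale, so $K\cdot\diam^2\ge-C^3\ve^2$. The constants do not depend on the dimension of $M$.

Next we allow local convergence. The following result removes a Euclidean factor from a limit space and lowers the dimension of the approximating manifolds by the same amount.

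\begin{thm}\label{thm:factor}
Let $(M_i,p_i)$ be complete Riemannian $n$-manifolds with
\begin{equation}\label{eq:local}
   K\ge-\ve_i\quad\text{on }B(p_i,1/\ve_i),\qquad \ve_i\to0,
\end{equation}
converging to $\R^k\times Y$, where $Y$ is compact. For large $i$, there are closed connected submanifolds $F_i\subset M_i$ of dimension $n-k$, and metrics $\hat g_i$ on $F_i$ that are $(1+o(1))$-bi-Lipschitz to the induced ones, such that
\[
   K_{\hat g_i}\ge-o(1),\qquad d_{GH}((F_i,\hat g_i),Y)\to0 .
\]
If $Y$ is a point, then $F_i$ is diffeomorphic to the regular fiber of $M_i$.
\end{thm}

After a slow blow-up, Theorem \ref{thm:factor} applies at every regular point of every limit of $n$-manifolds with $K\ge-1$. It settles Problem \ref{prob}(2).

\begin{cor}\label{cor:gen}
A closed manifold is almost nonnegatively curved in the generalized sense if and only if it is almost nonnegatively curved.
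\end{cor}

Fukaya and Yamaguchi \cite{FY} conjectured that manifolds of almost nonnegative Ricci curvature fiber over nilmanifolds, up to finite covers, with a curvature condition on the fiber. That conjecture is false, but a version for sectional curvature was proved in \cite[Theorem C]{KPT}, with a fiber that is almost nonnegatively curved in the generalized sense. We can now drop this qualification.

\begin{cor}\label{cor:nil}
Every almost nonnegatively curved manifold has a finite cover that is a fiber bundle over a nilmanifold, with a simply connected, almost nonnegatively curved fiber.
\end{cor}

We next turn to singular points of the limit. In the absence of collapse, Kapovitch \cite{Ka1} approximated spaces of directions by convex hypersurfaces, using strictly concave functions. A collapsed manifold may contain short closed geodesics everywhere, and then no such functions exist on balls of definite size. For topological restrictions in the collapsed case, see \cite{Ka2}.

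\begin{thm}\label{thm:link}
Let complete $n$-manifolds $(M_i,g_i,p_i)$ with $K\ge-1$ converge to $(X,p)$, where $\dim X\ge2$. Let $r_i\to0$ so slowly that $(r_i^{-1}M_i,p_i)$ converges to the tangent cone $T_pX$. For large $i$, there are compact smooth domains $D_i$ with
\[
   B(p_i,(1-o(1))r_i)\subset D_i\subset B(p_i,(1+o(1))r_i),
\]
and metrics $e^{2\varphi_i}r_i^{-2}g_i$ on $D_i$ with $\sup|\varphi_i|\to0$, for which
\begin{enumerate}
\item $D_i$ has $K\ge-o(1)$ and convex boundary;
\item $\pa D_i$ is connected, has $K\ge-o(1)$, and converges in its intrinsic metric to the space of directions $\Sigma_pX$.
\end{enumerate}
\end{thm}

Thus $\Sigma_pX$ is again a limit under a lower curvature bound, with the same codimension of collapse as $X$, and the theorem can be iterated. The bound in (2) cannot be made positive: for $\R^2\times S^1$ with a shrinking circle, $\pa D_i$ is a torus.

Finally we consider manifolds with boundary, in the class
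\begin{equation}\label{eq:class}
   K_M\ge\kappa,\qquad K_{\pa M}\ge\nu,\qquad \II_{\pa M}\ge-\lambda
\end{equation}
of \cite{YZ2}. By the Gauss equation it contains, for a suitable $\nu$, the class $K_M\ge\kappa$, $|\II_{\pa M}|\le\lambda$ of \cite{YZ}. We call a $k$-dimensional Alexandrov space \emph{almost regular} if all its points are $(k,\delta)$-strained, for a sufficiently small $\delta=\delta(k)$.

\begin{thm}\label{thm:inrad}
Let compact $n$-manifolds $M_i$ satisfying \eqref{eq:class} inradius collapse to a compact almost regular Alexandrov space $N$, and put $\ve_i=d_{GH}(M_i,N)+\inrad(M_i)$. For large $i$, there is a locally trivial fiber bundle
\[
   F_i\to M_i\to N
\]
whose projection is an $o(1)$-approximation. The fiber $F_i$ is compact and connected, and has a metric with nonempty totally geodesic boundary and
\begin{equation}\label{eq:inrad}
   K\ge-C/\ve_i,\qquad \diam\le C\ve_i,
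\end{equation}
where $C$ is independent of $i$. Moreover, one of the following holds:
\begin{itemize}
\item[(a)] $F_i$ is diffeomorphic to $W_i\times[0,1]$ for a closed manifold $W_i$;
\item[(b)] $W_i:=\pa F_i$ is connected.
\end{itemize}
In both cases $W_i$ also has a metric satisfying \eqref{eq:inrad}.
\end{thm}

In particular $K\cdot\diam^2\ge-C^3\ve_i$. So we obtain the two types of bundles in \cite[Theorem 1.4]{YZ} with almost nonnegative curvature in the usual sense. Conversely, products with $N$ show that every almost nonnegatively curved manifold, closed or with totally geodesic boundary, occurs as a fiber over any closed Riemannian manifold $N$.

The paper is arranged as follows.

Section \ref{sec:prelim} collects the known results that we use.

Section \ref{sec:dom} contains the main idea. The second fundamental form of a fiber need not be bounded, but it is dominated by the Hessian of one semiconcave function $E$ with small gradient. We replace the induced metric $g$ by $e^{cE}(g+16\,dE^2)$. The term $dE^2$ produces curvature that is quadratic in $\Hess E$ and absorbs the negative terms of the Gauss equation. What remains is linear in $\Hess E$, and is absorbed by the conformal factor. Related graph metrics were proposed by Petrunin \cite[Section 9]{Pe}, and used by Lebedeva \cite{Le}, to deform a space while keeping a lower curvature bound. Here they create a bound that the induced metric does not have.

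In Section \ref{sec:local} we prove Theorems \ref{thm:factor} and \ref{thm:link} and the two corollaries. For Theorem \ref{thm:factor}, the function $E$ is a sum of distance functions from opposite points. Jiang and Yao \cite{JY} add such sums to the components of a fibration to make them semiconcave, in order to prove local triviality.

In Section \ref{sec:fib} we prove an equivariant form of Theorem \ref{thm:fib}. As in \cite{Fu} and \cite{Ya}, the fibration is built from averaged distance functions.

In Section \ref{sec:inrad} we apply this to the double of Wong's extension, with a collar whose width tends to zero, and obtain Theorem \ref{thm:inrad}.

\section{Preliminaries}\label{sec:prelim}

We use the following conventions.
\begin{itemize}
\item Ambient manifolds and base spaces are connected. Manifolds have no boundary unless one is mentioned. Curvature bounds are vacuous in dimension at most one.
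\item The distance is written $|x,y|$, and $rX$ is the space $X$ with distances multiplied by $r$.
\item An \emph{$\ve$-approximation} changes distances by at most $\ve$ and has $\ve$-dense image.
\item A submersion $f$ is \emph{$\ve$-almost Riemannian} if $\bigl||df(v)|-1\bigr|\le\ve$ for all unit vectors $v$ normal to the fibers.
\item The sign of $\II_{\pa M}$ is such that convex boundaries have $\II\ge0$.
\item Conditions on convergent sequences of points are understood to apply to subsequences as well.
\end{itemize}
For Alexandrov spaces and strainers we refer to \cite{BGP}.

\subsection{Semiconcave functions}

A continuous function $u$ is \emph{$\Lambda$-concave} if $u(\gamma(t))-\Lambda t^2/2$ is concave along every unit speed geodesic $\gamma$. Let $A$ be a closed set, and suppose that $K\ge-a^2$, $a\ge0$, along the minimal geodesics from $A$ to an open set $U$. By Hessian comparison,
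\begin{equation}\label{eq:comp}
\begin{aligned}
   &|A,\cdot\,|\ \text{ is $(1/r+a)$-concave on }U\cap\{|A,\cdot\,|>r\},\\
   &\tfrac12|A,\cdot\,|^2\ \text{ is $(1+ar)$-concave on }U\cap\{|A,\cdot\,|<r\}.
\end{aligned}
\end{equation}

\begin{thm}[\cite{GW}]\label{thm:GW}
Let $u$ be $\Lambda$-concave on an open subset of a Riemannian manifold $(M,g)$. For every compact subset of its domain and every $\delta>0$, there is a smooth function $\tilde u$ satisfying $|\tilde u-u|\le\delta$ and $\Hess\tilde u\le(\Lambda+\delta)g$ on that subset.
\end{thm}

All our gradient estimates come from the next observation.

\begin{lem}\label{lem:grad}
Let $\psi$ be smooth with $\Hess\psi\le\Lambda g$, $\Lambda\ge0$, on the closed ball $B=\bar B(x,r)$ of a complete manifold. Then
\[
   \max_B\psi-\psi(x)-\frac{\Lambda r^2}2\le r|\nabla\psi(x)|\le\psi(x)-\min_B\psi+\frac{\Lambda r^2}2 .
\]
\end{lem}

\begin{proof}
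For a unit vector $\xi$ at $x$ and $0\le t\le r$, we have
\begin{equation}\label{eq:taylor}
   \psi(\exp_xt\xi)\le\psi(x)+t\,d\psi(\xi)+\Lambda t^2/2 .
\end{equation}
For the first inequality, go to a maximum point of $\psi$. For the second, take $t=r$ and $\xi$ opposite to $\nabla\psi(x)$.
\end{proof}

\subsection{Regular fibers}\label{ssec:regular}

Suppose that complete manifolds $(M_i,p_i)$ satisfy \eqref{eq:local} and converge to $(\R^k,0)$. We call a sequence of uniformly Lipschitz $C^1$-maps $f_i:B(p_i,1)\to\R^k$ \emph{regular} if
\begin{enumerate}
\item[(R1)] $f_i(x_i)\to y$ whenever $x_i\to y$;
\item[(R2)] $\liminf\langle df_i(\xi_i),\theta\rangle>0$ whenever $x_i\to0$, $x_i'\to\theta$, $|\theta|=1$, and $\xi_i$ is the unit initial vector of a minimal geodesic from $x_i$ to $x_i'$.
\end{enumerate}
The fibrations of \cite{Ya} are regular: they are shown to be submersions precisely by proving that $df_i(\xi_i)$ is close to $\theta$. The same holds for smoothed distance coordinates. The \emph{regular fiber} of $M_i$ is $f_i^{-1}(0)$. It does not depend on the construction:

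\begin{lem}\label{lem:unique}
If $f_i$ and $f_i'$ are regular sequences, then for large $i$ their zero sets are diffeomorphic closed manifolds.
\end{lem}

\begin{proof}
Put $f_i^t=(1-t)f_i+tf_i'$ for $0\le t\le1$. By (R1), the zeros of $f_i^t$ converge to $0$, uniformly in $t$. Suppose that, for infinitely many $i$, the image of $df_i^{t_i}$ at some zero $x_i$ is orthogonal to a unit vector $\theta_i$. We may assume $\theta_i\to\theta$. Choosing $x_i'\to\theta$ and applying (R2) to both sequences gives a contradiction. So for large $i$, the set $\{(x,t):f_i^t(x)=0\}$ is a compact $C^1$-manifold on which $t$ is a submersion onto $[0,1]$. Its two ends are $C^1$-diffeomorphic, and a $C^1$-structure determines the smooth structure up to diffeomorphism.
\end{proof}

\begin{defn}[\cite{KPT}]\label{def:gen}
A closed manifold $F$ is \emph{almost nonnegatively curved in the generalized sense} if, for some $k\ge0$, there are complete metrics $g_i$ on $F\times\R^k$ and points $p_i$ such that $K\ge-1/i$ on $B(p_i,i)$, the pointed manifolds converge to $(\R^k,0)$, and the regular fibers are diffeomorphic to $F$ for all large $i$.
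\end{defn}

\subsection{Almost regular spaces and gluing}

The following two results are needed only for Theorem \ref{thm:inrad}.

\begin{thm}[{\cite[Theorem 6.1]{KMS}, cf.\ \cite[Theorem 3.3]{JY}}]\label{thm:KMS}
Given $k$ and $\tau>0$, there is $\delta>0$ such that every compact $k$-dimensional Alexandrov space whose points are all $(k,\delta)$-strained is $(1+\tau)$-bi-Lipschitz homeomorphic to a closed smooth Riemannian manifold.
\end{thm}

\begin{thm}[\cite{Kos}, cf.\ \cite{Sch}]\label{thm:Kos}
Glue two compact Riemannian manifolds with $K\ge\kappa$ along isometric unions of boundary components, and assume that the sum of the two second fundamental forms is positive semidefinite. For every $\delta>0$, the glued manifold has a smooth metric with $K\ge\kappa-\delta$ that is $(1+\delta)$-bi-Lipschitz to the glued metric and agrees with it outside the $\delta$-neighborhood of the gluing hypersurface.
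\end{thm}

\section{Level sets of dominated maps}\label{sec:dom}

In this section $(M,g)$ is complete, $U\subset M$ is open, $k\ge1$ and $\Lambda\ge0$. For a map $\Phi:U\to\R^k$ and $\theta\in\R^k$, we write $\Phi^\theta=\langle\Phi,\theta\rangle$.

\begin{defn}\label{def:dom}
A smooth map $\Phi:U\to\R^k$ is \emph{$\Lambda$-dominated} by a smooth function $E:U\to\R$ if, for every unit vector $\theta$,
\[
   \tfrac12\le|\nabla\Phi^\theta|\le2,\qquad |\nabla E|\le\tfrac1{10},\qquad \Hess(E+\Phi^\theta)\le\Lambda g .
\]
\end{defn}

The last inequality then holds for all $|\theta|\le1$. The set $F=\Phi^{-1}(0)$ is a smooth submanifold. We first estimate its curvature and then its intrinsic distance.

\subsection{Curvature}

The induced metric itself obeys no lower curvature bound.

\begin{ex}
Let $\psi$ be a smooth convex function on $\R$ with $\psi(0)=\psi'(0)=0$ and $|\psi'|\le1/10$. On $\{|x|<1\}\subset\R^3$, the function $\Phi=z-x^2/2+\psi(y)$ is $1$-dominated by $E=-\psi(y)$. The curvature of $F$ at the origin is $-\psi''(0)$, which can be arbitrarily negative.
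\end{ex}

\begin{prop}\label{prop:curv}
Let $\Phi$ be $\Lambda$-dominated by $E$, and assume $K_M\ge\kappa$ on $U$, where $\kappa\le0$. If $c$ is a constant with $E\ge c$ on $F$, then the metric
\begin{equation}\label{eq:metric}
   \hat g=e^{32\Lambda(E-c)}\,(g+16\,dE\otimes dE)
\end{equation}
on $F$ has sectional curvature at least $\kappa-35\Lambda^2$.
\end{prop}

\begin{proof}
Let $A$ be the vector-valued second fundamental form of $F$. On $TF$, define
\[
   Q=\Lambda g-\Hess^ME,\qquad H=\Hess^FE,\qquad P=\Lambda g-H .
\]
Definition \ref{def:dom} gives $|\Hess^M\Phi(v,v)|\le Q(v,v)$. Differentiating $\Phi$ twice along a geodesic of $F$, we get $d\Phi(A(v,v))=-\Hess^M\Phi(v,v)$. Since $|d\Phi(w)|\ge|w|/2$ for normal vectors $w$, it follows that $|A(v,v)|\le2Q(v,v)$. Moreover
\[
   P(v,v)=Q(v,v)-dE(A(v,v))\ge\tfrac45Q(v,v).
\]
Therefore
\begin{equation}\label{eq:AP}
   P\ge0,\qquad |A(v,v)|\le\tfrac52P(v,v).
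\end{equation}

Fix a plane $\sigma$ tangent to $F$, and a $g$-orthonormal basis $v,w$ of $\sigma$ with $dE(w)=0$. Below, $\det$ and $\tr$ refer to restrictions to $\sigma$, computed in this basis.

\smallskip
\emph{Step 1: the Gauss equation.} We claim that
\begin{equation}\label{eq:gauss}
   \langle A(v,v),A(w,w)\rangle-|A(v,w)|^2\ge-\tfrac{25}2\det P .
\end{equation}
We may assume that $P$ is positive definite on $\sigma$; otherwise replace it by $P+\delta g$ and let $\delta\to0$. Under a change of basis, both sides of \eqref{eq:gauss} are multiplied by the square of the determinant of the change. So it suffices to check the inequality in a $P$-orthonormal basis $a,b$. By \eqref{eq:AP}, each of the vectors
\[
   A(a,a),\quad A(b,b),\quad A(a,b)=\tfrac14\bigl(A(a+b,a+b)-A(a-b,a-b)\bigr)
\]
has norm at most $5/2$. This proves \eqref{eq:gauss}. Hence the induced metric satisfies
\[
   K_F(\sigma)\ge\kappa-\tfrac{25}2\det P .
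\]

\smallskip
\emph{Step 2: the graph metric.} The metric $g_1=g+16\,dE\otimes dE$ is that of the graph of $4E$ in $F\times\R$. Put
\[
   W=1+16|\nabla^FE|^2,\qquad J=1+16\,dE(v)^2,
\]
so that $1\le J\le W\le1.16$. The vectors $v/\sqrt J$ and $w$ are $g_1$-orthonormal. The graph has second fundamental form $4H/\sqrt W$, and we have the standard formulas
\begin{equation}\label{eq:graph}
   J\,K_{g_1}(\sigma)=K_F(\sigma)+\frac{16}W\det H,\qquad \Hess^{g_1}E=\frac HW .
\end{equation}
Now $\det H=\det P-\Lambda\tr P+\Lambda^2$, while $\det P\ge0$ and $16/W>25/2$. Together with Step 1 and $\kappa\le0$, this gives
\begin{equation}\label{eq:K1}
   K_{g_1}(\sigma)\ge\kappa-\frac{16\Lambda}{WJ}\tr P .
\end{equation}

\smallskip
\emph{Step 3: the conformal factor.} We have $\hat g=e^{2\varphi}g_1$ with $\varphi=16\Lambda(E-c)\ge0$. For a $g_1$-orthonormal basis $e_1,e_2$ of $\sigma$, the conformal change formula reads
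\begin{equation}\label{eq:conf}
   e^{2\varphi}K_{\hat g}(\sigma)=K_{g_1}(\sigma)-\sum_{j=1}^2\bigl(\Hess^{g_1}\varphi(e_j,e_j)-d\varphi(e_j)^2\bigr)-|d\varphi|^2_{g_1}.
\end{equation}
By \eqref{eq:graph} and $P\ge0$,
\begin{align*}
   -\sum_{j=1}^2\Hess^{g_1}\varphi(e_j,e_j)
   &=\frac{16\Lambda}W\Bigl(\frac{P(v,v)-\Lambda}J+P(w,w)-\Lambda\Bigr)\\
   &\ge\frac{16\Lambda}{WJ}\tr P-32\Lambda^2 .
\end{align*}
The first term cancels the last term of \eqref{eq:K1}. Since $|d\varphi|^2_{g_1}\le(16\Lambda/10)^2\le3\Lambda^2$, we obtain $e^{2\varphi}K_{\hat g}(\sigma)\ge\kappa-35\Lambda^2$. The right side is nonpositive and $\varphi\ge0$, so the proposition follows.
\end{proof}

\subsection{Intrinsic distance}

To control the diameter of $F$, we push curves into $F$ by the gradient flow of a semiconcave function, in the spirit of \cite{KPT} and \cite{Pe}.

\begin{prop}\label{prop:dist}
Let $\Phi$ be $\Lambda$-dominated by $E$. Let $\gamma$ be a piecewise smooth curve in $U$ joining $x,y\in F$, and put $m=\max|\Phi\circ\gamma|$. If the closed $24m$-neighborhood of $\gamma$ lies in $U$, then $x$ and $y$ can be joined in $F$ by a curve of length at most
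\[
   e^{8\Lambda m}L(\gamma)+48m .
\]
\end{prop}

\begin{proof}
For $s>0$ put $\psi_s=E-\sqrt{|\Phi|^2+s^2}$. The function $a\mapsto\sqrt{|a|^2+s^2}$ on $\R^k$ is convex, and its gradient has norm less than one. Hence
\[
   \Hess\psi_s\le\Lambda g,\qquad |\nabla\psi_s|\le3 .
\]
So the flow of $\nabla\psi_s$ is defined on $\gamma$ up to time $8m$. During this time it moves points along paths of length at most $24m$, and it multiplies lengths by at most $e^{8\Lambda m}$.

At a point with $|\Phi|\ge s$, put $\theta=\Phi/|\Phi|$ and $b=|\nabla\Phi^\theta|\ge1/2$. Along the flow,
\[
   \frac d{dt}|\Phi|\le\frac b{10}-\frac{b^2}{\sqrt2}\le-\frac18 .
\]
Thus the set $\{|\Phi|\le s\}$ contains the trajectories of $x$ and $y$, and also the image of $\gamma$ at time $8m$. These three arcs form a curve from $x$ to $y$ with the required length bound, inside a fixed compact subset of $U$. Let $s\to0$ and apply the Arzel\`a--Ascoli theorem.
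\end{proof}

\begin{lem}\label{lem:conv}
Let complete manifolds $(M_i,p_i)$ converge to a proper space $(X,p)$. Let $Z\subset X$ be a compact set whose induced length metric $d_Z$ is finite and continuous. Let $\Phi_i$ be $\Lambda$-dominated on $U_i\subset M_i$, with $\Lambda$ independent of $i$, and put $F_i=\Phi_i^{-1}(0)$. Assume that
\begin{enumerate}
\item every sequence $x_i\in F_i$ subconverges to a point of $Z$;
\item there is $a>0$ such that, whenever $x_i\to x\in Z$, we have $B(x_i,a)\subset U_i$ for large $i$ and $\Phi_i(x_i)\to0$.
\end{enumerate}
Then $F_i$ is compact and connected for large $i$, and converges in its intrinsic metric to $(Z,d_Z)$.
\end{lem}

\begin{proof}
For large $i$, the set $F_i$ is bounded and its $a$-neighborhood lies in $U_i$, so it is compact. Let $x_i\to x\in Z$. Moving from $x_i$ in the direction of $-\nabla|\Phi_i|$, we reach $F_i$ within length $2|\Phi_i(x_i)|$. Thus every point of $Z$ is a limit of points of $F_i$.

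Now let $x_i,y_i\in F_i$ converge to $x,y\in Z$. By (1) and the lower semicontinuity of length, $\liminf d_{F_i}(x_i,y_i)\ge d_Z(x,y)$. On the other hand, a shortest path in $Z$ from $x$ to $y$ is a uniform limit of broken geodesics $\gamma_i$ in $M_i$ from $x_i$ to $y_i$ with $\limsup L(\gamma_i)\le d_Z(x,y)$. By (2), $\max|\Phi_i\circ\gamma_i|\to0$ and Proposition \ref{prop:dist} applies. Hence $d_{F_i}(x_i,y_i)\to d_Z(x,y)$. Since this holds for all such sequences, the lemma follows.
\end{proof}

\section{Local structure of collapse}\label{sec:local}

In this section we apply the preceding results near regular and singular points of limit spaces.

\subsection{Regular fibers and Euclidean factors}

\begin{proof}[Proof of Theorem \ref{thm:factor}]
We may assume that $k\ge1$ and $p_i\to(0,q)$. Denote by $y=(y_1,\dots,y_k)$ the projection of $\R^k\times Y$ to $\R^k$, and by $e_j$ the standard basis. Put $D=\diam Y$.

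Let $R_i\to\infty$ sufficiently slowly, and choose points $a^\pm_{ij}\in M_i$ corresponding to $(\mp R_ie_j,q)$ under the Gromov--Hausdorff approximations. Then $|a^\pm_{ij},\cdot\,|-R_i$ converges to $\pm y_j$, uniformly on $B(p_i,D+5)$. By \eqref{eq:comp} and Theorem \ref{thm:GW}, there are smooth functions $u^\pm_{ij}$ on this ball with
\[
   u^\pm_{ij}\to\pm y_j\ \text{ uniformly},\qquad \Hess u^\pm_{ij}\le o(1)\,g_i .
\]
Define
\[
   \Phi_i=(u^+_{i1},\dots,u^+_{ik}),\qquad E_i=\sum_{j=1}^k(u^+_{ij}+u^-_{ij}).
\]
For $|\theta|\le1$, the function $E_i+\Phi_i^\theta$ is a linear combination of the $u^\pm_{ij}$ with coefficients in $[0,2]$. Therefore, uniformly in $\theta$,
\begin{equation}\label{eq:lin}
   E_i+\Phi_i^\theta\to\langle y,\theta\rangle,\qquad \Hess(E_i+\Phi_i^\theta)\le\Lambda_ig_i,\qquad 0\le\Lambda_i\to0 .
\end{equation}
Apply Lemma \ref{lem:grad} with $r=1$, first for $\theta=0$ and then for $|\theta|=1$. We find that
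\[
   |\nabla E_i|\to0,\qquad |\nabla\Phi_i^\theta|\to1\quad(|\theta|=1),
\]
uniformly on $U_i=B(p_i,D+2)$. Thus $\Phi_i$ is $\Lambda_i$-dominated by $E_i$ on $U_i$ for large $i$.

By Lemma \ref{lem:conv} with $Z=\{0\}\times Y$, the zero set $F_i\subset U_i$ of $\Phi_i$ is closed and connected, and converges intrinsically to $Y$. Let $\hat g_i$ be the metric \eqref{eq:metric} with $c=\min_{F_i}E_i$. It is $(1+o(1))$-bi-Lipschitz to the induced metric, and Proposition \ref{prop:curv} gives
\[
   K_{\hat g_i}\ge-\ve_i-35\Lambda_i^2 .
\]

Suppose that $Y$ is a point. Then the $\Phi_i$ satisfy (R1). For $\xi_i$ and $\theta$ as in (R2), formulas \eqref{eq:taylor} and \eqref{eq:lin} give $d(E_i+\Phi_i^\theta)(\xi_i)\ge1-o(1)$. Since $|\nabla E_i|\to0$, (R2) holds. By Lemma \ref{lem:unique}, $F_i$ is diffeomorphic to the regular fiber.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gen}]
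Let $F$ be as in Definition \ref{def:gen}. Theorem \ref{thm:factor}, with $Y$ a point, provides metrics on $F$ with $K\ge-o(1)$ and diameters tending to zero. The converse is the case $k=0$, after rescaling.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nil}]
By \cite[Theorem C]{KPT}, some finite cover is a fiber bundle over a nilmanifold whose fiber is simply connected and almost nonnegatively curved in the generalized sense. Apply Corollary \ref{cor:gen} to the fiber.
\end{proof}

\subsection{Singular points}

Here we use the distance from a far sphere. Its level sets are almost convex, so a conformal change suffices.

\begin{proof}[Proof of Theorem \ref{thm:link}]
We work in $r_i^{-1}M_i$, where $K\ge-r_i^2$. Write $g$ for this metric, and put $\rho=|p_i,\cdot\,|$. Every point of $T_pX$ lies on a ray from the vertex. Hence, if $R_i\to\infty$ sufficiently slowly, the distance from $M_i\setminus B(p_i,R_i)$ equals $R_i-\rho+o(1)$ on $B(p_i,6)$. By \eqref{eq:comp} and Theorem \ref{thm:GW}, there are smooth functions $u_i,w_i$ on $B(p_i,5)$ and positive numbers $\mu_i\to0$ with
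\begin{align*}
   u_i&=1-\rho+o(1), & \Hess u_i&\le\mu_ig,\\
   w_i&=\rho^2/2+o(1), & \Hess w_i&\le2g .
\end{align*}
Put $U_i=\{|\rho-1|<1/40\}$ and
\[
   E_i=u_i+w_i=\tfrac12+\tfrac12(\rho-1)^2+o(1).
\]
For large $i$, the Hessians of $E_i$ and $E_i\pm u_i$ are at most $3g$. Lemma \ref{lem:grad} with $r=1/40$ gives $|\nabla E_i|\le1/20+o(1)$ on $U_i$. With $r=1/2$, it gives $|\nabla u_i|\to1$ on $U_i$, and a uniform bound for $|\nabla w_i|$ on $B(p_i,2)$. In particular, $u_i$ is $3$-dominated by $E_i$ on $U_i$.

Let $D_i=\{u_i\ge0\}$. This is a compact smooth domain satisfying the stated inclusions, with outer normal $\mathbf n=-\nabla u_i/|\nabla u_i|$. On $\pa D_i$ we have
\[
   \II=-\frac{\Hess u_i}{|\nabla u_i|}\ge-2\mu_ig,\qquad dw_i(\mathbf n)=dE_i(\mathbf n)+|\nabla u_i|\ge\frac12 .
\]
Set $\varphi_i=4\mu_iw_i$. In the metric $e^{2\varphi_i}g$, the second fundamental form of $\pa D_i$ is $e^{\varphi_i}(\II+d\varphi_i(\mathbf n)g)\ge0$. The conformal change formula \eqref{eq:conf} gives
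\[
   e^{2\varphi_i}K\ge-r_i^2-16\mu_i-16\mu_i^2|\nabla w_i|^2
\]
on $D_i$. This proves (1), and the curvature bound in (2) follows from the Gauss equation.

Since $\dim X\ge2$, the unit sphere $Z$ of $T_pX$ with its length metric is $\Sigma_pX$. The rest of (2) follows from Lemma \ref{lem:conv}, applied to $u_i$ and $Z$.
\end{proof}

\section{The fibration theorem}\label{sec:fib}

In this section we construct a global fibration in which every fiber is the zero set of a dominated map. For use in Section \ref{sec:inrad}, we allow a finite symmetry group and a small multiplicative error in the approximation.

\begin{thm}\label{thm:quant}
For each $k\ge1$ there are positive constants $\ve(k)$ and $C=C(k)$ with the following property. Let $N$ be a closed Riemannian $k$-manifold with
\begin{equation}\label{eq:bdd}
   \operatorname{inj}N\ge10,\qquad |K_N|\le1,\qquad |\nabla^jR_N|\le1\quad(1\le j\le3).
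\end{equation}
Let $(M,g)$ be closed with $K_M\ge-1$. Let $\tau\ge0$ and $\eta>0$ satisfy $\ve:=\tau+\eta\le\ve(k)$, and let $h:M\to N$ be a map with $\eta$-dense image such that
\[
   \bigl||h(x),h(x')|-|x,x'|\bigr|\le\tau|x,x'|+\eta\qquad(x,x'\in M).
\]
Then there are a smooth fiber bundle $f:M\to N$ with connected fibers $F_z$, and a smooth family of metrics $g_z$ on $F_z$, such that
\begin{enumerate}
\item $|f(x),h(x)|\le C\ve$, and $f$ is $C\sqrt\ve$-almost Riemannian;
\item $g\le g_z\le(1+C\ve)g$ on $TF_z$, and $K_{g_z}\ge-C$;
\item $\diam(F_z,g_z)\le C\eta$.
\end{enumerate}
If a finite group $G$ acts isometrically on $M$ with orbits of diameter at most $\eta$, then $f$ and the metrics $g_z$ can be chosen $G$-invariant.
\end{thm}

Throughout the proof, $C$ and the constants in $O(\cdot)$ depend only on $k$, and $\ve(k)$ is taken sufficiently small.

\subsection{Averaged distance functions}

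For $b\in N$, choose $\hat b\in M$ with $|h(\hat b),b|\le2\eta$, in such a way that $b\mapsto\hat b$ is Borel and takes finitely many values. By \eqref{eq:comp} and Theorem \ref{thm:GW}, there is a smooth function on $M$ that is $\ve$-close to $|\hat b,\cdot\,|$ and has Hessian at most $6g$ outside $B(\hat b,1/4)$. We choose one such function for each value of $\hat b$, and let $u_b$ be its average over $G$. Then
\begin{equation}\label{eq:ub}
\begin{aligned}
   &\Hess u_b\le6g &&\text{outside }B(\hat b,1/3),\\
   &u_b(x)=|b,h(x)|+O(\ve) &&\text{if }|b,h(x)|\le3 .
\end{aligned}
\end{equation}

Fix a smooth radial function $\chi\ge0$ on $\R^k$, supported in $\{1<|v|<2\}$, such that $\int\langle v,\theta\rangle^2|v|^{-1}\chi(v)\,dv=1$ for unit vectors $\theta$. For $z\in N$, define $\Phi_z:M\to T_zN$ and $E_z:M\to\R$ by
\begin{align*}
   \Phi_z(x)&=-\int_{T_zN}u_{\exp_zv}(x)\,v\,\chi(v)\,dv,\\
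   E_z(x)&=2\int_{T_zN}\bigl(u_{\exp_zv}(x)-|v|\bigr)\chi(v)\,dv .
\end{align*}
The substitution $b=\exp_zv$ gives
\begin{equation}\label{eq:kernel}
   \Phi_z(x)=\int_NV(z,b)\,u_b(x)\,db .
\end{equation}
Here the kernel $V(z,b)\in T_zN$ is smooth and vanishes unless $1<|z,b|<2$. By \eqref{eq:bdd}, $|V|+|\nabla_zV|\le C$. There is a similar formula for $E_z$. In particular, $\Phi_z(x)$ and $E_z(x)$ are smooth in $(z,x)$.

\begin{lem}\label{lem:dom}
On $U_z=B(\hat z,\sqrt\ve)$ we have, for all unit vectors $\theta\in T_zN$,
\[
   |E_z|\le C\ve,\qquad |\nabla E_z|\le C\sqrt\ve,\qquad \bigl||\nabla\Phi_z^\theta|-1\bigr|\le C\sqrt\ve .
\]
Moreover, $\Phi_z$ is $\Lambda$-dominated by $E_z$ on $U_z$, where $\Lambda=24\int\chi$.
\end{lem}

\begin{proof}
Let $|\theta|\le1$. Up to an additive constant,
\[
   E_z+\Phi_z^\theta=\int\bigl(2-\langle v,\theta\rangle\bigr)\,u_{\exp_zv}\,\chi(v)\,dv,
\]
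and $0\le2-\langle v,\theta\rangle\le4$ on the support of $\chi$. So \eqref{eq:ub} gives $\Hess(E_z+\Phi_z^\theta)\le\Lambda g$ on $B(\hat z,1/2)$.

Put $r=\sqrt\ve$, and let $y=\exp_z^{-1}\circ\,h$ on $B(\hat z,3r)$. Then $|y|=O(r)$, and $y$ changes distances by $O(\ve)$. By \eqref{eq:ub} and Taylor's formula in $N$,
\[
   u_{\exp_zv}=|v|-\langle v,y\rangle/|v|+O(\ve)\qquad(1<|v|<2).
\]
Integrating, we obtain
\begin{equation}\label{eq:approx}
   \Phi_z=y+O(\ve),\qquad E_z=O(\ve)\qquad\text{on }B(\hat z,3r).
\end{equation}

Let $x\in U_z$. Lemma \ref{lem:grad} gives $|\nabla E_z(x)|=O(r)$. Now let $|\theta|=1$ and $\psi=E_z+\Phi_z^\theta$. The image of $B=\bar B(x,r)$ under $y$ is within Hausdorff distance $O(\ve)$ of the Euclidean $r$-ball about $y(x)$. By \eqref{eq:approx}, both $\max_B\psi-\psi(x)$ and $\psi(x)-\min_B\psi$ equal $r+O(\ve)$. Lemma \ref{lem:grad} gives $|\nabla\psi(x)|=1+O(r)$, and the assertions follow.
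\end{proof}

\subsection{The fibration and its fibers}

\begin{proof}[Proof of Theorem \ref{thm:quant}]
\emph{Step 1: the map $f$.} For $x\in M$, consider the vector field $Z_x(z)=\Phi_z(x)$ on $N$. We compare it with the vector fields
\[
   \bar Z_q(z)=-\int_{T_zN}|\exp_zv,q|\,v\,\chi(v)\,dv=\int_NV(z,b)\,|b,q|\,db\qquad(q\in N).
\]
By \eqref{eq:bdd}, $\bar Z_q(z)$ is smooth on $\{|q,z|<1/4\}$, with derivatives up to second order bounded by $C$. It vanishes on the diagonal. There its derivative in $q$ is the identity, by the normalization of $\chi$. Hence its covariant derivative in $z$ on the diagonal is $-\id$.

By \eqref{eq:ub} and \eqref{eq:kernel}, the field $Z_x$ is $C\ve$-close to $\bar Z_{h(x)}$ in the $C^1$-norm on $B(h(x),1/4)$. In normal coordinates centered at $h(x)$, we can therefore write
\[
   Z_x(z)=-z+S(z),\qquad |S(0)|\le C\ve,\qquad |dS(z)|\le C(|z|+\ve).
\]
For a small $\rho=\rho(k)>0$, the map $S$ is a $\frac12$-contraction of the closed $\rho$-ball into itself. So $Z_x$ has exactly one zero in $B(h(x),\rho)$. We call it $f(x)$. It satisfies
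\[
   |f(x),h(x)|\le C\ve,\qquad \nabla Z_x=-\id+O(\ve)\ \text{ at }f(x).
\]

If $x'$ is close to $x$, then $|h(x),h(x')|\le2\ve$. By uniqueness, $f$ therefore agrees near $x$ with the solution given by the implicit function theorem. Thus $f$ is smooth, and
\[
   df_x=(\id+O(\ve))\circ(d\Phi_z)_x\qquad\text{for }z=f(x).
\]
Uniqueness also shows that $f$ is $G$-invariant, and that
\begin{equation}\label{eq:fiber}
   F_z=f^{-1}(z)=\Phi_z^{-1}(0)\cap U_z\subset B(\hat z,C\ve).
\end{equation}
Now (1) follows from Lemma \ref{lem:dom}. Being a submersion between closed connected manifolds, $f$ is a fiber bundle.

\smallskip
\emph{Step 2: the metrics.} Define $g_z$ on $F_z$ by \eqref{eq:metric}, with $E=E_z$ and $c=-C\ve$, where $C$ is the constant of Lemma \ref{lem:dom}. These metrics are $G$-invariant and depend smoothly on $z$. Lemma \ref{lem:dom} and Proposition \ref{prop:curv} give (2).

\smallskip
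\emph{Step 3: the diameter.} We claim that $|x,x'|\le C\eta$ for all $x,x'\in F_z$. For $\tau=0$ this is contained in \eqref{eq:fiber}.

In general, suppose that no choice of $\ve(k)$ and $C$ makes the claim true. Then there is a sequence of examples with $\ve_j\to0$, containing points $x_j,x_j'\in F_{z_j}$ whose distances $d_j$ satisfy $d_j/\eta_j\to\infty$. By \eqref{eq:fiber}, $d_j=O(\ve_j)$, so $B(x_j,3d_j)\subset U_{z_j}$ for large $j$. Since $d_j$, $\tau_j$ and $\eta_j/d_j$ tend to zero, the maps $h_j$ show that $(d_j^{-1}M_j,x_j)$ converges to $(\R^k,0)$.

By Lemma \ref{lem:dom}, the maps $d_j^{-1}\Phi_{z_j}$ subconverge to a $1$-Lipschitz map of the closed unit ball of $\R^k$ into itself. Lifting radial segments horizontally from $x_j$, we see that this map is onto. A surjective $1$-Lipschitz self-map of a compact metric space is an isometry. But our map sends both $0$ and the unit vector $\lim x_j'$ to $0$. This contradiction proves the claim.

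Finally, apply Proposition \ref{prop:dist} to a minimal geodesic of $M$ from $x$ to $x'$. Here $m\le2|x,x'|\le C\eta$, so the required neighborhood lies in $U_z$. Thus $x$ and $x'$ are joined in $F_z$ by a curve of length at most $C\eta$. Hence $F_z$ is connected, and (3) follows from (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fib}]
There is nothing to prove if $N$ is a point. Otherwise choose $s=s(N)\le1$ so small that $s^{-1}N$ satisfies \eqref{eq:bdd}. Apply Theorem \ref{thm:quant} to $s^{-1}M$ and $s^{-1}N$, with $\tau=0$ and $\eta=2\ve/s$, and scale back.
\end{proof}

\section{Inradius collapse to almost regular spaces}\label{sec:inrad}

In this section we prove Theorem \ref{thm:inrad}. As in \cite{Wo} and \cite{YZ}, we attach a warped collar and pass to the double. The collar in \cite{YZ} has a fixed width, whereas ours has width $t\to0$. This costs curvature of order $-1/t$, but it yields fibers of diameter $O(t)$.

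\begin{proof}[Proof of Theorem \ref{thm:inrad}]
We may assume $\lambda>0$. We fix a large $i$, and write $M=M_i$ and $t=\ve_i$. In this proof, $C$ denotes constants independent of $i$.

\smallskip
\emph{Step 1: the double.} Equip $\pa M\times[0,t]$ with the metric
\[
   dr^2+\phi(r)^2g_{\pa M},\qquad \phi(r)=1-\lambda r+\frac{\lambda r^2}{2t}.
\]
We have $1-\lambda t/2\le\phi\le1$ and $|\phi'|\le\lambda$. The sectional curvatures of this metric are at least
\[
   \min\Bigl\{-\frac{\phi''}{\phi},\ \frac{\nu-(\phi')^2}{\phi^2}\Bigr\}\ge-\frac Ct .
\]
The boundary part $\{r=0\}$ is isometric to $\pa M$ and has second fundamental form $\lambda g_{\pa M}$. We glue it to $\pa M$ and apply Theorem \ref{thm:Kos} with $\delta=t/2$. The result is a smooth manifold $\tilde M$ with $K\ge-C/t$. Stretching a thin collar of $\pa M$ gives a diffeomorphism $M\to\tilde M$ that moves points by at most $Ct$.

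Since $\phi$ is even about $r=t$, the double $\hat M$ of $\tilde M$ is a closed smooth Riemannian manifold. The group $G=\mathbb Z_2$ acts on it by the reflection in $H=\pa\tilde M$. As $\inrad(M)\le t$, every point lies within $Ct$ of $H$. So the $G$-orbits have diameter at most $Ct$.

The inclusion $M\to\hat M$ and the natural retraction $\hat M\to M$ are both $(1+Ct)$-Lipschitz, and the retraction moves points by at most $Ct$. Since the diameters of the $M_i$ are bounded, we conclude that
\[
   K_{\hat M}\ge-C/t,\qquad d_{GH}(\hat M,N)\le Ct .
\]

\smallskip
\emph{Step 2: the fibration.} If $N$ is a point, let $f$ be the constant map. Otherwise put $k=\dim N$ and $\tau=\ve(k)/2$. By Theorem \ref{thm:KMS}, which fixes our choice of $\delta(k)$, the space $N$ is $(1+\tau)$-bi-Lipschitz homeomorphic to a closed Riemannian manifold $N'$.

Let $s=c\sqrt t$, with a small constant $c>0$ chosen so that $s^{-1}\hat M$ has $K\ge-1$. For large $i$, the manifold $s^{-1}N'$ satisfies \eqref{eq:bdd}, and Theorem \ref{thm:quant} applies with $\eta=Ct/s\le\ve(k)/2$. Scaling back, we obtain a $G$-invariant fiber bundle $f:\hat M\to N'$. As a map to $N$, it is a $Cs$-approximation. Its fibers $\hat F$ are connected and have $G$-invariant metrics with
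\[
   K\ge-C/t,\qquad \diam\hat F\le Ct .
\]

By invariance, $df$ vanishes on the normals to $H$. Hence $f|_H$ is a submersion, and in particular it is onto. It follows that $f|_{\tilde M}$ is a fiber bundle with fiber $F=\hat F\cap\tilde M=\hat F/G$. This fiber is connected and satisfies \eqref{eq:inrad}. Its boundary $\hat F\cap H$ is nonempty, and it is totally geodesic because it is the fixed point set of an isometry of $\hat F$. Composing with the diffeomorphism $M\to\tilde M$ gives the required bundle.

\smallskip
\emph{Step 3: the two types.} If $\dim F=1$, then $F$ is an interval and (a) holds. Suppose $\dim F\ge2$. The manifold $t^{-1/2}F$ has $K\ge-C$, totally geodesic boundary, and inradius at most $C\sqrt t$. By \cite[Theorem 1.5]{YZ}, once this inradius is small, $\pa F$ has at most two components, and if it has two then $F$ is diffeomorphic to the product of one of them with an interval. This gives (a) or (b).

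Let $W$ be a component of $\pa F$. It is totally geodesic, so $K_W\ge-C/t$. The intrinsic diameter of a boundary component is bounded in terms of the dimension, the diameter, a lower curvature bound and a bound on $|\II|$ (\cite{Wo}; see \cite[Section 2.3]{YZ}). Applying this to $t^{-1}F$, we get $\diam W\le Ct$.
\end{proof}

\begin{rem}
The bound $K_{\pa M}\ge\nu$ enters only through the curvature of the collar. The problem raised in \cite[Section 7]{YZ}, of working with the bounds on $K_M$ and $\II_{\pa M}$ in \eqref{eq:class} alone, is not settled here.
\end{rem}

\end{document}
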